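# A third main term in the count of quartic $D_4$-fields by conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of quartic $D_4$-fields of conductor at most $X$ is
$$c_1X\log X+c_2X+c_3X^{3/4}\log X+c_4X^{3/4}+O(X^{3/4-\delta}),$$
where $\delta>0$ and $c_3$ is an explicit positive Euler product. The same holds for each signature, and with arbitrary local conditions at finitely many places.

## 1. Introduction

A *$D_4$-field* is a quartic field $L$ whose Galois closure has dihedral group of order 8. It has a unique quadratic subfield $K$. Its *conductor* $C(L)=|\operatorname{Disc}L/\operatorname{Disc}K|$ is the Artin conductor of the associated two-dimensional representation. Let $N(X)$ count isomorphism classes of $D_4$-fields with $C(L)\le X$.

### Previous results

- Altuğ, Shankar, Varma and Wilson [ASVW] proved $N(X)=c_1X\log X+O(X\log\log X)$, and likewise for each signature. They expressed $c_1$ as a product of local masses.
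- Friedrichsen [Fr] proved $N(X)=c_1X\log X+c_2X+O(X^{11/12+\epsilon})$, also with finitely many local conditions.
- Alberts and Bucur [AB, §1.4] reduced the error term for $N(X)$ to $O(X^{39/44+\epsilon})$. This is the best bound we know of.

Over $\mathbb F_q(t)$ with $q$ large, Ahlquist [Ah] used the Riemann hypothesis for curves to obtain two main terms with error $O(X^{3/4+\epsilon})$.

### New results

We show unconditionally that the error in the two-term formula is asymptotic to a positive multiple of $X^{3/4}\log X$, and we obtain a power saving beyond $X^{3/4}$.

A *local type* $\tau$ at a place $v$ of $\mathbb Q$ is an isomorphism class of pairs $(L_v,K_v)$ of étale algebras, with $K_v=\mathbb Q_v[\sqrt d]$ and $L_v=K_v[\sqrt x]$. Put $d'=N_{K_v/\mathbb Q_v}x$. Let $C(\tau)$ be the $p$-part of $\operatorname{Disc}L_p/\operatorname{Disc}K_p$ if $v=p$, and $1$ if $v=\infty$.

A *specification* $\Sigma=(\Sigma_v)$ consists of nonempty sets of local types, with $\Sigma_v$ containing every type for almost all $v$. Let $N_\Sigma(X)$ count the $D_4$-fields of conductor at most $X$ whose local types lie in $\Sigma$.

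For $z\in\mathbb Q_v^\times/\mathbb Q_v^{\times2}$ define
$$\gamma_\infty(z)=\frac{2\Gamma(1/4)}{(2\pi)^{1/4}}\begin{cases}\sin\frac{3\pi}8&z>0,\\ \cos\frac{3\pi}8&z<0,\end{cases}\qquad
\gamma_p(z)=\begin{cases}1+p^{-1/4}+p^{-1/2}&z=1,\\ 1-p^{-1/4}+p^{-1/2}&z\ne1\text{ unramified},\\ p^{-f/4}&\operatorname{Disc}\mathbb Q_p(\sqrt z)=p^f>1.\end{cases}$$
With $(\,,)_v$ the Hilbert symbol, put
$$\Delta_v(\tau)=\frac12\sum_z(d',z)_v\,\gamma_v(z)\gamma_v(dz),\qquad m_v=\sum_{\tau\in\Sigma_v}\frac{\Delta_v(\tau)}{|\operatorname{Aut}\tau|\,C(\tau)^{3/4}}.$$

**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for every specification $\Sigma$,*
$$N_\Sigma(X)=c_1X\log X+c_2X+c_3X^{3/4}\log X+c_4X^{3/4}+O_\Sigma(X^{3/4-\delta}).$$
*The constants $c_i$ depend on $\Sigma$, and*
$$c_3=\frac{\zeta(1/2)^2}{12}\,m_\infty\prod_p(1-p^{-1})^2(1-p^{-1/2})^2m_p>0 .$$

**Theorem 2.** *The series $\Phi_\Sigma(s)=\sum_LC(L)^{-s}$ over the same fields continues meromorphically to $\Re s>2/3$. Its only poles there are one of order at most 2 at $s=1$ and one of order exactly 2 at $s=3/4$. For $U\in C_c^\infty(0,\infty)$ with Mellin transform $\widetilde U$,*
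$$\sum_LU(C(L)/X)=\sum_{s_0\in\{1,3/4\}}\operatorname{Res}_{s=s_0}\Phi_\Sigma(s)\widetilde U(s)X^s+O(X^{2/3+\epsilon}).$$

**Corollary 3.** *For the family of all $D_4$-fields with $r$ pairs of complex embeddings, Theorem 1 holds with*
$$c_3=\lambda_r\,\frac{\Gamma(1/4)^2\zeta(1/2)^2}{48\sqrt{2\pi}}\prod_p(1-p^{-1})^2(1-p^{-1/2})^2m_p,\qquad(\lambda_0,\lambda_1,\lambda_2)=(1,\sqrt2,1+\sqrt2).$$
*Here $m_2=(25+13\sqrt2)/4$, and for odd $p$*
$$m_p=1+2p^{-1/2}+5p^{-1}+5p^{-3/2}+4p^{-2}+p^{-5/2}.$$

The constants $c_1,c_2$ are those of the earlier asymptotics. By the mass formula ([ASVW, Theorem 3], [Fr, Theorem 1.2]), the values of $c_1$ for the three signatures are in the ratio $1:2:3$. The fractions printed in Theorem 1 of the April 2017 version of [ASVW] differ from that formula. The only counting result that our proofs use is the bound $N(X)\ll X\log X$.

The $\delta$ we obtain is small, and we do not compute it. We do not give a closed form for $c_4$.

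### Method

We count quadratic extensions of $K$ by Poisson summation, in the spirit of [CDO]. We then apply the outer automorphism of $D_4$, the key tool of [ASVW], to the *dual* sum. This leaves double character sums over finitely many fixed quadratic algebras.

These sums are sieved versions of the double Dirichlet series of Goldfeld and Hoffstein [GH], whose polar line $u+w=3/2$ produces the new terms (compare [Če]). A product of two such series also occurs in [CO]. Multiple Dirichlet series were applied to $D_4$-fields in [SV] and [AB].

The quadratic large sieve handles smooth sums, but for the sharp cutoff it stops at $X^{3/4+\epsilon}$. We pass this barrier with a version of Burgess's method [Bu] for lattice points near a conic.

Implied constants may depend on $\Sigma$, on $\epsilon$ and on fixed weight functions. The value of $\epsilon$ may change from line to line.

## 2. Reduction to a double character sum

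### 2.1. Poisson summation

For an étale algebra $E$ write $H(E)=E^\times/E^{\times2}$. If $E$ is étale over $\mathbb Q$ and $f_v$ is a function on $H(E_v)$, put
$$\widehat f_v(y)=|\mu_2(E_v)|^{-1}\sum_{x\in H(E_v)}f_v(x)(x,y)_{E_v}.$$

**Lemma 4.** *If $f_v$ is the indicator function of the unit classes for almost all $v$, then*
$$\sum_{x\in H(E)}\prod_vf_v(x)=\sum_{y\in H(E)}\prod_v\widehat f_v(y).$$

*Proof.* At odd primes the indicator function of the unit classes is its own transform. So for a large finite set $S'$ of places, both sums run over the group $\mathcal U$ of $S'$-units modulo squares. It has order $\prod_{v\in S'}|\mu_2(E_v)|$. By class field theory, $\mathcal U$ embeds in $\prod_{v\in S'}H(E_v)$ as its own annihilator. Apply Poisson summation in this finite group. ∎

### 2.2. The generating series

Fix a finite set $S$ of places containing $2$, $\infty$ and every place where $\Sigma$ imposes a condition. By additivity we may assume that $\Sigma_v$ is a single type for each $v\in S$. Let $C_S$ be the product of the conductors of these types.

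Realise $D_4$ as the group of signed $2\times2$ permutation matrices, and let $k=\mathbb Q$ or $\mathbb Q_v$. Conjugacy classes of homomorphisms $\rho:\operatorname{Gal}(\bar k/k)\to D_4$ correspond to isomorphism classes $\tau$ of pairs $(K,x)$, with $K/k$ quadratic étale and $x\in H(K)$. Here $\rho=\operatorname{Ind}_K\chi_x$, where $\chi_x$ is the quadratic character of $x$, and the centraliser of $\rho$ is $\operatorname{Aut}(K[\sqrt x],K)$. Thus for a conjugation-invariant function $f$,
$$\frac14\sum_\rho f(\rho)=2\sum_\tau\frac{f(\tau)}{|\operatorname{Aut}\tau|}=\sum_K\frac1{|\mu_2(K)|}\sum_{x\in H(K)}f(K,x).\tag{2.1}$$

Let $\phi$ be conjugation by $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. This involution of $D_4$ swaps the diagonal and antidiagonal reflections. If $\phi(K,y)=(F,z)$, then $F=k[\sqrt{Ny}]$ and $\operatorname{Ind}_K\chi_y\cong\operatorname{Ind}_F\chi_z$.

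For $v\in S$ let $f_v$ be the indicator function of $\Sigma_v$. For $p\notin S$ define $f_p(\rho)$ according to a generator of inertia:

| generator | $I$ | diagonal reflection | antidiagonal reflection | $-I$, or of order 4 |
|---|---|---|---|---|
| $f_p$ | $1$ | $p^{-u}$ | $p^{-w}$ | $p^{-u-w}$ |

Put $\Xi(u,w)=\frac14\sum_\rho\prod_vf_v(\rho)$. Each $D_4$-field comes from four surjective $\rho$. Hence the surjective $\rho$ contribute $C_S^s\Phi_\Sigma(s)$ to $\Xi(s,s)$.

Apply (2.1), and then Lemma 4 to each Dirichlet coefficient. This gives $\Xi=\frac14\sum_\rho\prod_v\widehat f_v(\rho)$.

For $p\notin S$, the transform $\widehat f_p(K,y)$ vanishes unless $y$ is a unit class. In that case
$$\widehat f_p(K,y)=\begin{cases}1+\lambda(p)p^{-u}+(p,Ny)_p\,p^{-u-w}&K\text{ unramified at }p,\\ p^{-w}(1+\lambda(p)p^{-u})&K\text{ ramified at }p.\end{cases}\tag{2.2}$$
Here $\lambda(p)=\sum_{N\mathfrak p=p}\chi_y(\mathfrak p)$ is the $p$-th coefficient of the $L$-function of $\operatorname{Ind}_K\chi_y$.

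*From now on, ideals and integers that index Dirichlet series are prime to $S$.* For $z\in H(F)$, let $\mathfrak f_z$ be the prime-to-$S$ part of the conductor of $\chi_z$, and put $n_z=N\mathfrak f_z$. Each squarefree ideal equals $\mathfrak f_z$ for $O(1)$ classes $z$.

Substitute $(K,y)=\phi(F,z)$. Then $y$ is a unit class at $p\notin S$ exactly when $F$ is unramified at $p$ and $p^2\nmid n_z$. In that case:

- $K$ ramifies at $p$ exactly when $p\mid n_z$;
- $\lambda(p)=\sum_{N\mathfrak p=p}\chi_z(\mathfrak p)$;
- $(p,Ny)_p=\psi(p)$, where $\psi$ is the quadratic character of $F$.

Using (2.1) again and expanding (2.2), we obtain
$$\Xi=\sum_F|\mu_2(F)|^{-1}\,\Psi_{F,W_F},\qquad W_F(z)=\prod_{v\in S}\widehat f_v(\phi(F_v,z)).\tag{2.3}$$
The sum is over the finitely many quadratic étale algebras unramified outside $S$. For any function $W$ on $\prod_{v\in S}H(F_v)$, we have written
$$\Psi_{F,W}(u,w)=\sum_{j,\mathfrak a,\mathfrak b}\frac{\psi(j)\,\mu^2(jN\mathfrak a)\,\mu^2(jN\mathfrak b)\,\Theta_W(\mathfrak a,\mathfrak b)}{(jN\mathfrak a)^u(jN\mathfrak b)^w},\qquad
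\Theta_W(\mathfrak a,\mathfrak b)=\sum_{z:\ \mathfrak f_z=\mathfrak b}W(z)\chi_z(\mathfrak a).\tag{2.4}$$

At an odd prime $\mathfrak p$, the Fourier transform swaps the function $z\mapsto\chi_z(\mathfrak p)$ with the indicator function of the ramified classes. So Lemma 4 gives the reciprocity law
$$\Theta_W(\mathfrak a,\mathfrak b)=\Theta_{\widehat W}(\mathfrak b,\mathfrak a)\qquad(\mathfrak a,\mathfrak b\text{ squarefree}).\tag{2.5}$$

Write $\Psi=\Psi_{F,W}=\sum c(a,b)a^{-u}b^{-w}$, so that $c(a,b)\ll(ab)^\epsilon$. Let $\kappa=1$ if $F$ is a field and $\kappa=2$ if $F=\mathbb Q^2$. Put
$$P(u,w)=\big((u-1)(w-1)(u+w-\tfrac32)\big)^\kappa .$$
Sections 3–5 prove the following for every $F$ and $W$.

**Theorem 5.**

(a) *$P\Psi$ extends holomorphically to $\Re u,\Re w>2/3$. On $u=w$ it has polynomial growth in closed vertical strips.*

(b) *For an absolute $\delta>0$,*
$$\sum_{ab\le X}c(a,b)=\mathcal M(X)+O(X^{3/4-\delta}),\qquad\mathcal M(X)=\sum_{s_0\in\{1,3/4\}}\operatorname{Res}_{s=s_0}\Psi(s,s)\frac{X^s}s.$$

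### 2.3. Deduction of Theorems 1 and 2

We must remove the non-surjective $\rho$ from $\Xi(s,s)$. Those with image in the rotation subgroup have the form $\chi\oplus\bar\chi$ with $\chi^4=1$. There are $O(X^{1/2+\epsilon})$ of these with conductor at most $X$.

The others have image in one of two Klein four-groups, whose intersection consists of rotations. Homomorphisms into either group are pairs of quadratic characters, weighted by the product of their conductors. By (2.5) over $\mathbb Q$, their series is a finite linear combination of functions
$$L^S(s,\chi_1)L^S(s,\chi_2)/\zeta^S(2s)^2 .$$
These have no pole in $\Re s>1/2$ other than $s=1$. By the hyperbola method, their summatory functions equal the polar term plus $O(X^{1/2+\epsilon})$.

The bound $N(X)\ll X\log X$ of [ASVW] forces the pole of $\Phi_\Sigma$ at $1$ to have order at most 2. So Theorem 5 implies Theorems 1 and 2, apart from the value and positivity of $c_3$. These are established in §6.

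## 3. Three expansions and a mean value estimate

Möbius inversion gives
$$\psi(j)\mu^2(jN\mathfrak a)=\sum_{\mathfrak m\mid\mathfrak a}e(j,\mathfrak m).\tag{3.1}$$
The function $e$ is multiplicative, $|e|\le1$, and $e$ is supported on pairs for which $j$ is squarefree and
$$h:=j^2N\mathfrak m\quad\text{is squarefull.}$$
For example, at a split prime not dividing $j$ this follows from
$$(1+x_1+x_2)(1-x_1)(1-x_2)=1-x_1^2-x_1x_2-x_2^2+x_1^2x_2+x_1x_2^2 .$$
All sums over $(j,\mathfrak m)$ are restricted to such pairs. By Rankin's trick, for squarefree $r$,
$$\sum_{(j,\mathfrak m):\ h\ll X,\ r\mid h}h^{-1/2}\ll X^\epsilon/r.\tag{3.2}$$

Put $L(s,z)=\sum_{\mathfrak a}\chi_z(\mathfrak a)N\mathfrak a^{-s}$. Its only possible pole is at $s=1$, of order at most $\kappa$. By (3.1),
$$\Psi(u,w)=\sum_{j,\mathfrak m}e(j,\mathfrak m)\,j^{-u-w}N\mathfrak m^{-u}Z_{j,\mathfrak m}(u,w),\tag{3.3}$$
where
$$Z_{j,\mathfrak m}(u,w)=\sum_z\mu^2(jn_z)W(z)\chi_z(\mathfrak m)L(u,z)n_z^{-w}.\tag{E1}$$
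We also use this definition, and the next two expansions, for $F=\mathbb Q$.

Summing over $z$ first gives
$$Z_{j,\mathfrak m}=\sum_{\mathfrak a}N\mathfrak a^{-u}\,Y_W(\mathfrak{am},w),\qquad Y_W(\mathfrak n,w)=\sum_z\mu^2(jn_z)W(z)\chi_z(\mathfrak n)n_z^{-w}.\tag{E2}$$
Let $\mathfrak n_0$ be the product of the primes dividing $\mathfrak n$ to an odd power. Put $\mathcal Z(\mathfrak n)=\{y:\mathfrak f_y=\mathfrak n_0\}$ and $\sigma_0=\frac12+\epsilon$. By (2.5),
$$Y_W(\mathfrak n,w)=\sum_{y\in\mathcal Z(\mathfrak n)}\widehat W(y)\prod_{p\notin S,\ p\nmid j}\Big(1+p^{-w}\sum_{N\mathfrak p=p,\ \mathfrak p\nmid\mathfrak n}\chi_y(\mathfrak p)\Big).\tag{3.4}$$
Each product is $L(w,y)$ times a function that is holomorphic for $\Re w>1/2$ and is $O((jN\mathfrak n)^\epsilon)$ for $\Re w\ge\sigma_0$.

Quadratic characters have root number $1$, so
$$L(u,z)=\gamma_S(u,z)\,n_z^{1/2-u}L(1-u,z).$$
The factor $\gamma_S(u,z)$ depends only on $u$ and the classes of $z$ at $S$. It is holomorphic for $\Re u<1$, and it is $O((1+|u|)^{[F:\mathbb Q](1/2-\Re u)})$ in closed vertical strips there. For $F=\mathbb Q$ we have $\gamma_S(3/4,z)=\prod_{v\in S}\gamma_v(z)$. For $\Re u<0$ and $\Re(u+w)>3/2$ we obtain
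$$Z_{j,\mathfrak m}=\sum_{\mathfrak a}N\mathfrak a^{u-1}\,Y_{W\gamma_S(u,\cdot)}(\mathfrak{am},u+w-\tfrac12).\tag{E3}$$

We use the quadratic large sieve of Heath-Brown [HB] and Goldmakher–Louvel [GL, Theorem 1.1]. For a fixed number field and coefficients supported on squarefree ideals, it gives
$$\sum_{n_z\le Q}\Big|\sum_{N\mathfrak a\le M}\lambda_{\mathfrak a}\chi_z(\mathfrak a)\Big|^2\ll(QM)^\epsilon(Q+M)\sum|\lambda_{\mathfrak a}|^2.\tag{3.5}$$
In [GL] this is stated for a Hecke family. Our form follows because, away from finitely many primes, each $\chi_z$ is a member of the family in [GL, §2] times one of finitely many characters.

**Lemma 6.** *Let $Q,T\ge1$.*

(a) *If $F$ is a quadratic field and $|t|\le T$, then*
$$\sum_{N\mathfrak a\le Q}\ \sum_{y\in\mathcal Z(\mathfrak{am})}|L(\sigma_0+it,y)|^2\ll(QTN\mathfrak m)^\epsilon\big(Q+(QN\mathfrak m)^{1/2}T\big).$$

(b) *If $F=\mathbb Q$, then*
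$$\sum_{a\le Q}\sum_{y\in\mathcal Z(a)}\int_{-T}^T|L(\sigma_0+it,y)|^2dt\ll(QT)^{1+\epsilon}.$$

Part (b) is essentially due to Jutila.

*Proof.* Suppose the analytic conductors are $O(\mathcal Q)$. Use the approximate functional equation [IK, Theorem 5.3] and Mellin inversion of its weight. At the cost of $\mathcal Q^\epsilon$, this replaces $L$ by polynomials
$$\sum_{N\mathfrak n\le\mathcal Q^{1/2+\epsilon}}\lambda_{\mathfrak n}\chi_y(\mathfrak n)N\mathfrak n^{-1/2-it}$$
with bounded coefficients independent of $y$ and $t$. Extracting the square part of $\mathfrak n$ costs only logarithms.

For (a), write $\mathfrak a=\mathfrak d\mathfrak e^2\mathfrak a_1$, where $\mathfrak d\mid\mathfrak m_0$ and $\mathfrak a_1$ is squarefree and prime to $\mathfrak m_0$. Fix $\mathfrak d$ and $\mathfrak e$. Let $y_0$ generate $\mathfrak m_0\mathfrak d^{-1}$ times an ideal of bounded norm. Then $y=y_0y_1$ with $n_{y_1}\ll Q/N\mathfrak e^2$, and $\chi_y=\chi_{y_0}\chi_{y_1}$ away from a fixed finite set of primes. Absorb $\chi_{y_0}$ into the coefficients and apply (3.5), with $\mathcal Q=QN\mathfrak m\,T^2/N\mathfrak e^2$. Summing over $\mathfrak d$ and $\mathfrak e$ gives (a).

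For (b), the polynomials have length $(QT)^{1/2+\epsilon}$. Argue as in (a) if $T\le Q$. If $T>Q$, use the mean value theorem for Dirichlet polynomials. ∎

For $T\ge1$ define
$$\mathcal R(Q,\mathfrak m)=\sum_{N\mathfrak a\le Q}N\mathfrak a^{-1/2}\sum_{y\in\mathcal Z(\mathfrak{am})}\int_{\mathbb R}\frac{|L(\sigma_0+it,y)|\,dt}{(1+|t|)(1+|t|/T)^2}.$$

**Lemma 7.** *Let $F$ be quadratic étale, and let $Q,D,T\ll X^{O(1)}$. Then*
$$\sum_{(j,\mathfrak m):\ h\ll X,\ N\mathfrak m\le D}h^{-1/2}\,\mathcal R(Q,\mathfrak m)\ll X^\epsilon\big(Q^{1/2}+(QDT^2)^{1/4}\big).$$

*Proof.* Split $N\mathfrak a$ and $1+|t|$ into dyadic ranges, of sizes $Q'$ and $T'$. If $F$ is a field, use Cauchy–Schwarz, Lemma 6(a) and (3.2).

If $F=\mathbb Q^2$, write $\mathfrak a=(a_1,a_2)$ and $y=(y_1,y_2)$. Then $|L(s,y)|\le|L(s,y_1)|^2+|L(s,y_2)|^2$, and by symmetry we treat the first term. Group the pairs $(j,\mathfrak m)$ by the first component $r$ of $\mathfrak m_0$. By (3.2), and omitting the factor $(1+T'/T)^{-2}$, a dyadic range contributes
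$$\ll\frac{X^\epsilon}{Q'^{1/2}}\sum_{a_2\ll Q'}\ \sum_{r\le D}\frac1r\sum_{a_1\ll Q'/a_2}\ \sum_{y_1\in\mathcal Z(a_1r)}\frac1{T'}\int_{|t|\ll T'}|L(\sigma_0+it,y_1)|^2dt .$$
Split $r$ dyadically and apply Lemma 6(b) to the variable $a_1r$. The result is $O((XT')^\epsilon Q'^{1/2})$, which suffices. ∎

## 4. Smooth sums

Let $V$ be smooth and supported in a fixed compact subset of $(0,\infty)^2$, with Mellin transform $\widetilde V(u,w)$. Call $V$ *$T$-admissible* if $\widetilde V/P$ is entire and, for every $k$ and for bounded real parts,
$$\widetilde V(u,w)\ll_k(1+|u+w|)^{-1}(1+|u+w|/T)^{-k}(1+|u-w|)^{-k}.\tag{4.1}$$
Put $A'=A/(jN\mathfrak m)$ and $B'=B/j$. Define
$$\begin{aligned}\mathcal S_{j,\mathfrak m}(A,B)&=\sum_{z,\mathfrak a}\mu^2(jn_z)W(z)\chi_z(\mathfrak{am})\,V\Big(\frac{N\mathfrak a}{A'},\frac{n_z}{B'}\Big)\\&=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}Z_{j,\mathfrak m}(u,w)\widetilde V(u,w)A'^uB'^w\,du\,dw .\end{aligned}$$
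This vanishes unless $A',B'\gg1$, and
$$\sum c(a,b)V(a/A,b/B)=\sum_{j,\mathfrak m}e(j,\mathfrak m)\mathcal S_{j,\mathfrak m}(A,B).$$

**Proposition 8.** *Let $X=AB$ and $1\le T\ll X^{1/4}$. If $V$ is $T$-admissible, then*
$$\sum_{j,\mathfrak m}|\mathcal S_{j,\mathfrak m}(A,B)|\ll X^{2/3+\epsilon}T^{1/3}.$$
*The implied constant depends linearly on finitely many of the constants in (4.1).*

*Proof.* Since $P$ divides $\widetilde V$, no contour shift below produces a residue. Let $t$ be any of $\Im u$, $\Im w$, $\Im(u+w)$. For fixed $t$, the integral of $|\widetilde V|$ over $\Im(u-w)$ is $O((1+|t|)^{-1}(1+|t|/T)^{-2})$. Note also that $A'B'=X/h$.

In (E1), restrict to $n_z\ll B'$ using the support of $V$, and move to $\Re u=\sigma_0$, $\Re w=1/2$. In (E2), restrict to $N\mathfrak a\ll A'$, move to $\Re u=1/2$, $\Re w=\sigma_0$, and use (3.4). We get the two bounds
$$\mathcal S_{j,\mathfrak m}\ll X^{1/2+\epsilon}h^{-1/2}\,\mathcal R(O(B'),(1)),\qquad \mathcal S_{j,\mathfrak m}\ll X^{1/2+\epsilon}h^{-1/2}\,\mathcal R(O(A'),\mathfrak m).\tag{4.2}$$

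For a third bound, move to $\Re w=k+2$ and then to $\Re u=-k$, and insert (E3). Put
$$A^*=B'T^2/A'=N\mathfrak m\,BT^2/A .$$
The term indexed by $\mathfrak a$ is $O(B'^2T\,N\mathfrak a^{-1}(A^*/N\mathfrak a)^k)$. So the terms with $N\mathfrak a>X^\epsilon A^*$ contribute $O(X^{-10})$ once $k$ is large. In the remaining terms move to $\Re u=1/2$ and $\Re(u+w-\frac12)=\sigma_0$, where $\gamma_S\ll1$. This gives
$$\mathcal S_{j,\mathfrak m}\ll X^{1/2+\epsilon}h^{-1/2}\,\mathcal R(X^\epsilon A^*,\mathfrak m)+X^{-10}.\tag{4.3}$$

Let $Y=\min(A,B)$. By (4.2), (3.2) and Lemma 7, applied in dyadic ranges of $N\mathfrak m$,
$$\sum|\mathcal S_{j,\mathfrak m}|\ll X^{1/2+\epsilon}\big(Y^{1/2}+(YT^2)^{1/4}\big).$$

Alternatively, for $N\mathfrak m\asymp D$, use the second bound in (4.2) or use (4.3), whichever gives the shorter sum. Its length is $Q\ll X^\epsilon\min(A/D,\,DBT^2/A)$. Thus $QD\ll X^\epsilon A$ and $Q^2\ll X^\epsilon BT^2$. Lemma 7 gives
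$$\sum|\mathcal S_{j,\mathfrak m}|\ll X^{1/2+\epsilon}T^{1/2}(A^{1/4}+B^{1/4})\ll X^{1/2+\epsilon}(XT^2/Y)^{1/4}.$$

Finally, $\min\big(Y^{1/2},(XT^2/Y)^{1/4}\big)\le(XT^2)^{1/6}$, and $(YT^2)^{1/4}\le X^{1/8}T^{1/2}\ll(XT^2)^{1/6}$. ∎

**Proof of Theorem 5(a).** For $V_0\in C_c^\infty((0,\infty)^2)$, the function $V=P(-x\partial_x,-y\partial_y)V_0$ is $1$-admissible, and $\widetilde V=P\widetilde V_0$. For $\Re u,\Re w>1$,
$$P\widetilde V_0\cdot j^{-u-w}N\mathfrak m^{-u}Z_{j,\mathfrak m}=\iint\mathcal S_{j,\mathfrak m}(A,B)A^{-u}B^{-w}\frac{dA\,dB}{AB}.$$
We can choose $\widetilde V_0$ nonzero at any given point. So Proposition 8 yields the following.

> (∗) After multiplication by $P$, each term of (3.3) extends holomorphically to $\Re u,\Re w>2/3$, and the sum converges locally uniformly there.

For the growth at $u=w=\sigma+it$, use $V_0(x,y)(xy)^{-it}$ with a fixed nonzero $V_0\ge0$. The constants in (4.1) are then polynomial in $t$. ∎

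Fix a smooth function $\theta$ on $\mathbb R$ with $\theta(x)=1$ for $x\le-1$ and $\theta(x)+\theta(-x)=1$. Put $\theta_T(x)=\theta(T\log x)$ and
$$\mathcal N_T(X)=\sum c(a,b)\,\theta_T(ab/X).$$

**Proposition 9.** *For $1\le T\le X^{1/4}$,*
$$\mathcal N_T(X)=\mathcal M(X)+O(X^{2/3+\epsilon}T^{1/3}+X^{1+\epsilon}T^{-2}).$$

*Proof.* We have $\widetilde\theta_T(s)=-s^{-1}\int\theta'(x)e^{sx/T}dx$. As $\theta'$ is even, this is $1/s+O(T^{-2})$ near $1$ and $3/4$.

There are finitely many fixed $U_i\in C_c^\infty(0,\infty)$, and coefficients $\beta_i=O(1)$, such that
$$U=\theta_T-\theta_1-\sum\beta_iU_i$$
has $\widetilde U(s)/P(s,s)$ entire. By Theorem 5(a) and a contour shift, the weight $\theta_1+\sum\beta_iU_i$ contributes the residues of $\Psi(s,s)\widetilde\theta_T(s)X^s$, plus $O(X^{2/3+\epsilon})$. These residues sum to $\mathcal M(X)+O(X^{1+\epsilon}T^{-2})$.

The function $U$ has support in a fixed compact set, and $\widetilde U(s)\ll_k(1+|s|)^{-1}(1+|s|/T)^{-k}$. By Paley–Wiener, $\widetilde U(s)/P(s,s)$ is the Mellin transform of a function $U_0$, also supported in a fixed compact set.

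Fix $g\in C_c^\infty(0,\infty)$ with $\int g(x)\,dx/x=1$. Put $V=P(-x\partial_x,-y\partial_y)[U_0(xy)g(x/y)]$. Then
$$\widetilde V(u,w)=\tfrac12P(u,w)\,\widetilde U_0\big(\tfrac{u+w}2\big)\,\widetilde g\big(\tfrac{u-w}2\big),\qquad U(xy)=\int_0^\infty V(x\lambda^{-1/2},y\lambda^{1/2})\frac{d\lambda}\lambda .$$
In particular $V$ is $T$-admissible. Apply Proposition 8 with $A=(X\lambda)^{1/2}$ and $B=(X/\lambda)^{1/2}$. Only $X^{-1}\ll\lambda\ll X$ contributes, so $U$ contributes $O(X^{2/3+\epsilon}T^{1/3})$. ∎

## 5. Removing the smoothing

Let $\eta>0$ be a small absolute constant, and let $X^{1/4-\eta}\le T\le X^{1/4+\eta}$.

**Proposition 10.** *If $\eta$ is small enough, then $\mathcal N_{2T}(X)-\mathcal N_T(X)\ll X^{3/4-\eta+\epsilon}$.*

This implies Theorem 5(b) with $\delta=\eta/4$. Indeed, apply Proposition 9 with $T=X^{1/4-\eta}$, and double $T$ until it exceeds $X^{1/4+\eta}$. At that point $\mathcal N_T(X)$ differs from the sharp sum by $O(X^{1+\epsilon}/T)$.

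In this section, $U\lessapprox V$ and $U=\widetilde O(V)$ mean that $|U|\ll X^{k\eta}V$ for some absolute constant $k$. We write $U\approx V$ if $U\lessapprox V\lessapprox U$. Thus $X\approx T^4$.

### 5.1. Dyadic blocks

Put $\omega(x)=\theta(2x)-\theta(x)$, an odd function supported in $[-1,1]$. We must bound the sum of the numerators in (2.4) against the weight $\omega(T\log(j^2N\mathfrak aN\mathfrak b/X))$.

Write $\mathfrak a_i,\mathfrak b_i,z_i$, for $1\le i\le\kappa$, for the components in the field factors of $F$. Insert smooth dyadic partitions of unity $g(N\mathfrak a_i/A_i)$ and $g(N\mathfrak b_i/B_i)$. In each block we may assume that $B_1$ is the least of the numbers $A_i,B_i$. This uses (2.5) and the symmetry between the components, and only changes $W$.

Now insert (3.1). The terms with $h>X^{4\eta}$ contribute
$$\ll X^\epsilon\sum_{X^{4\eta}<h\ll X,\ h\text{ squarefull}}\Big(1+\frac X{hT}\Big)\ll X^{3/4-\eta+\epsilon}.$$
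There remain $O(X^{2\eta+\epsilon})$ sums of the form
$$\mathcal B=\sum_{z,\mathfrak a}\mu^2(jn_z)W(z)\chi_z(\mathfrak{am})\,\omega\Big(T\log\frac{h\,n_zN\mathfrak a}X\Big)\prod_ig\Big(\frac{N(\mathfrak m_i\mathfrak a_i)}{A_i}\Big)g\Big(\frac{n_{z_i}}{B_i}\Big),$$
with $h\le X^{4\eta}$ and $\prod A_iB_i\approx T^4$.

**Lemma 11.** $\mathcal B\lessapprox T^3(B_1/T^{2/\kappa})^{1/6}$.

**Lemma 12.** *If $B_1\gtrapprox T^{2/\kappa}$, then $\mathcal B\lessapprox T^{3-1/72}$.*

These lemmas prove Proposition 10. By Lemma 11, there is an absolute $k$ such that $\mathcal B\ll X^{3/4-4\eta}$ whenever $B_1\le T^{2/\kappa}X^{-k\eta}$. For the other blocks, Lemma 12 gives the same bound once $\eta$ is small.

### 5.2. Proof of Lemma 11

Write
$$\omega(T\log x)=\frac1{2\pi T}\int\widehat\omega(t/T)x^{-it}dt .$$
Since $\widehat\omega(0)=0$, the range $|t|\le X^\eta$ contributes $\widetilde O(X/T^2)$, which is acceptable. The range $|t|>TX^\eta$ is negligible.

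In the remaining range we use Mellin inversion, with weights $\widetilde g(u-it)$ and $\widetilde g(w-it)$. These decay rapidly and $|t|>X^\eta$, so all residues at $u=1$, $w=1$ or $u+w=3/2$ are negligible. Put
$$\|y\|^2=T^{-1}\int_{|t|\le3TX^\eta}|L(\sigma_0+it,y)|^2dt .$$

Suppose $F$ is a field. Move the integral representing the $\mathfrak a$-sum to $\Re u=\sigma_0$. Lemma 6(a) bounds the contribution by
$$\lessapprox A_1^{1/2}\sum_{n_z\ll B_1}\|z\|\lessapprox T^2\big(B_1^{1/2}+B_1^{1/4}T^{1/2}\big).$$
This suffices, because $B_1\lessapprox T^2$.

Suppose $F=\mathbb Q^2$. By linearity we may take $W=W_1(z_1)W_2(z_2)$. Fix $t$ and $z_1$, and treat the sum over $\mathfrak a_1$ as above. The sum over $(\mathfrak a_2,z_2)$ is a double Mellin integral of the series $Z_{jn_{z_1},\mathfrak m_2}$ over $\mathbb Q$.

Apply (E2) or (E3) to that series, with the contour shifts used for (4.2) and (4.3). With (E2), we get a sum of length $\widetilde O(A_2)$ of $L$-values near height $t$. With (E3), we get a sum of length $\widetilde O(B_2T/A_2)$ of $L$-values near height $2t$. Choose the shorter, and put $Q=\min(A_2,B_2T/A_2)$.

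The resulting bounds are uniform in $z_1$. By Cauchy–Schwarz in $t$ and Lemma 6(b), the contribution is
$$\lessapprox(A_1A_2B_2)^{1/2}\Big(\sum_{n_{z_1}\ll B_1}\|z_1\|\Big)\Big(\sum_{a\lessapprox Q}a^{-1/2}\sum_{y\in\mathcal Z(a\mathfrak m_2)}\|y\|\Big)\lessapprox T^2(B_1Q)^{1/2}.$$
Since $A_1\ge B_1$, we have $Q\le(A_2B_2T)^{1/3}\lessapprox(T^5/B_1^2)^{1/3}$. The lemma follows. ∎

### 5.3. Proof of Lemma 12

Now every $A_i$ and $B_i$ is $\approx T^{2/\kappa}$. Let $\mathcal O$ be the maximal order of $F$. For $\alpha\in F\otimes\mathbb R$, let $|\alpha|$ be the larger absolute value of its two conjugates.

For each $z$ that occurs, $n=n_z\approx T^2$ is odd and squarefree, so $\mathcal O/\mathfrak f_z\cong\mathbb Z/n$. Moreover,
$$0\ne\gamma\in\mathfrak f_z\ \Longrightarrow\ |\gamma|\gtrapprox T.\tag{5.1}$$
For a field this follows from $n\mid N\gamma$. For $\mathbb Q^2$ it follows from $n_{z_1},n_{z_2}\approx T$. We will also use that $\mathcal O$ has $O(X^\epsilon)$ elements of size at most $X$ with a given nonzero norm.

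**Step 1: from ideals to lattice points.** Fix the ideal class of $\mathfrak a$, and an integral ideal $\mathfrak c$ in the inverse class. Write $\mathfrak{ac}=(\alpha)$, with $\alpha$ in a standard conical fundamental domain for the units. Then $|\alpha|\lessapprox T$.

Fix $\alpha$ modulo $q\mathfrak c$, where $q=8\prod_{p\in S}p$. Cut the fundamental domain into sectors of angle $\asymp T^{-1/2}$, on each of which the signs at real places are constant.

Choose an isomorphism $\ell=\ell_z:\mathfrak c/\mathfrak f_z\mathfrak c\to\mathbb Z/n$. Hilbert reciprocity gives
$$\chi_z(\mathfrak a)=\pm\Big(\frac{\ell(\alpha)}n\Big),$$
where the sign depends only on $z$, the fixed classes and the sector.

Let $\Omega(\alpha)$ be the smooth weight in $\mathcal B$, multiplied by the indicator function of the sector. It has total variation $O(1)$ on every line, because norms are polynomials of degree at most 2. On its support, $|N\alpha|=Y/n+\widetilde O(T)$, where $Y=XN\mathfrak c/h\approx T^4$.

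**Step 2: shifts along the conic.** Put $M=\lfloor T^{1/6}\rfloor$. Take $\alpha_0$ in the sector with $|\alpha_0|=1$, and let
$$\mathcal A=\{\beta\in q\mathfrak c:\ 0<|\beta|\le T^{1/3},\ |\operatorname{Tr}(\beta\bar\alpha_0)|\le T^{-1/6}\}.$$
These are the nonzero lattice points in a symmetric convex set of area $\gg T^{1/6}$. So $\#\mathcal A\gg T^{1/6}$, by van der Corput's form of Minkowski's theorem. We have
$$\sum_\alpha\Big(\frac{\ell(\alpha)}n\Big)\Omega(\alpha)=\frac1{M\,\#\mathcal A}\sum_{\beta\in\mathcal A}\sum_\alpha\sum_{b=1}^M\Big(\frac{\ell(\alpha)+b\,\ell(\beta)}n\Big)\Omega(\alpha+b\beta).$$

If the inner sum is nonzero, then $\alpha$ lies within $T^{1/2}$ of the support of $\Omega$. So each $\alpha$ arises from $\widetilde O(1)$ sectors, and $\alpha$ is a real multiple of $\alpha_0$ plus $\widetilde O(T^{1/2})$. Using $N(\alpha+b\beta)=N\alpha+b\operatorname{Tr}(\beta\bar\alpha)+b^2N\beta$, we find
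$$|\alpha|\lessapprox T,\qquad 0<|\beta|\le T^{1/3},\qquad\operatorname{Tr}(\beta\bar\alpha)\lessapprox T^{5/6},\qquad|N\alpha|=Y/n+\widetilde O(T).\tag{5.2}$$
In particular, both conjugates of $\alpha$ are $\approx T$ in absolute value.

The inner sum also vanishes unless $(\ell(\alpha):\ell(\beta))$ is a point of $\mathbb P^1(\mathbb Z/n)$. For $x=(x_0:x_1)\in\mathbb P^1(\mathbb Z/n)$ put
$$\mathcal E_n(x)=\max_{M'\le M}\Big|\sum_{b=1}^{M'}\Big(\frac{x_0+bx_1}n\Big)\Big|.$$
Let $\nu_R(z,x)$ count the pairs $\alpha,\beta\in\mathfrak c$ that satisfy (5.2), $R\le|\beta|<2R$ and $(\ell(\alpha):\ell(\beta))=x$. By partial summation, for some $R$ with $1\le R\le T^{1/3}$,
$$\mathcal B\lessapprox T^{-1/3}\sum_{z,x}\nu_R(z,x)\,\mathcal E_n(x).\tag{5.3}$$

**Step 3: the twelfth moment.** For an interval $I$ of integers,
$$\sum_{x\in\mathbb P^1(\mathbb Z/n)}\Big|\sum_{b\in I}\Big(\frac{x_0+bx_1}n\Big)\Big|^{12}\ll n^\epsilon\big(n|I|^6+n^{1/2}|I|^{12}\big).$$
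This is Burgess's estimate, and we recall the proof. Expand the power. There are $O(|I|^6)$ tuples $(b_1,\dots,b_{12})$ in which no value occurs exactly once, and we bound these trivially.

If $b_1$, say, occurs once, put $\Pi=\prod_{i>1}(b_1-b_i)$. The complete sum factors over the primes dividing $n$, and Weil's bound shows that it is $O(n^{1/2+\epsilon}\gcd(n,\Pi))$. The gcd has average $O(n^\epsilon)$, which proves the estimate.

Each interval $[1,M']$ is a union of $O(\log M)$ dyadic intervals. Hölder's inequality therefore gives $\sum_x\mathcal E_n(x)^{12}\lessapprox T^2M^6+TM^{12}\ll T^3$. Hence
$$\sum_{z,x}\mathcal E_n(x)^{12}\lessapprox T^5.\tag{5.4}$$

**Step 4: counting coincidences.** We claim that
$$\sum_{z,x}\nu_R(z,x)\lessapprox T^{19/6},\qquad\sum_{z,x}\nu_R(z,x)^2\lessapprox T^{19/6}.\tag{5.5}$$

There are $O(R^2)$ choices of $\beta$. Then $\alpha$ lies in a strip of length $\widetilde O(T)$ and width $\widetilde O(T^{5/6}/R)$. Given $\alpha$, there are $\widetilde O(T)$ choices of $z$. The total is $\widetilde O(T^{17/6}R)$, which proves the first bound.

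For the second bound, we count tuples $(z,\alpha,\beta,\alpha',\beta')$ in which both pairs give the same $x$. This implies
$$\gamma:=\alpha\beta'-\alpha'\beta\in\mathfrak f_z .$$
Use linear coordinates $\xi^+=\frac12\operatorname{Tr}\xi$ and $\xi^-$ on $F\otimes\mathbb R$, chosen so that $N\xi=(\xi^+)^2\pm(\xi^-)^2$. Then
$$\big|(\xi^-)^2-|N\xi|\big|\le(\xi^+)^2.\tag{5.6}$$

Put $\xi=\beta/\alpha$ and $k=|N\beta|$, and define $\xi',k'$ similarly. By (5.2), $|\xi|\approx R/T$, whereas $\xi^+\lessapprox T^{-7/6}$ is much smaller. Hence $k\approx R^2$. Also $|N\xi|=(kn/Y)(1+\widetilde O(1/T))$. So (5.6) and $R\le T^{1/3}$ give
$$|\xi^-|=(kn/Y)^{1/2}+\widetilde O(T^{-4/3}R^{-1}).\tag{5.7}$$

*Suppose $\gamma=0$.* Then $k'/k=|N\alpha'/N\alpha|=1+\widetilde O(1/T)$. As $k,k'$ are integers of size $O(T^{2/3})$, we get $k'=k$. Thus $(z,\alpha,\beta)$ leaves $\widetilde O(1)$ choices for $\beta'$, and then $\alpha'$ is determined. These tuples number $\widetilde O(T^{19/6})$.

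*Suppose $\gamma\ne0$.* Since $\gamma=\alpha\alpha'(\xi'-\xi)$, (5.1) gives $|\xi'-\xi|\gtrapprox1/T$. This is much larger than $(\xi'-\xi)^+$, so $N\gamma\neq0$. Hence $|N\gamma|=ln$ for an integer $l$ with $1\le l\lessapprox R^2$. By (5.6) and (5.7),
$$|N(\xi'-\xi)|=\frac nY\big(\sqrt k\pm\sqrt{k'}\big)^2+\widetilde O(T^{-7/3}).$$
Multiply by $|N\alpha\,N\alpha'|/n=Y^2n^{-3}(1+\widetilde O(1/T))$. This gives
$$l=\frac Y{n^2}\big(\sqrt k\pm\sqrt{k'}\big)^2+\widetilde O(T^{-1/3}).$$
For fixed $\beta,\beta',l$ and sign, this confines $n$ to an interval of length $\widetilde O(T^{5/3}/l)$. Summing over $l$, each pair $(\beta,\beta')$ allows $\widetilde O(T^{5/3})$ choices of $(z,\gamma)$.

Fix these as well. The tuple is now determined by $\vartheta=\alpha/\beta$. By (5.2) and (5.6),
$$\vartheta^+\lessapprox T^{5/6}R^{-2},\qquad|\vartheta^-|=(Y/nk)^{1/2}+\widetilde O(T^{2/3}R^{-3}).$$
The quantity $\alpha/\beta-\alpha'/\beta'=\gamma/(\beta\beta')$ is fixed. So the difference of two possible values of $\vartheta$ multiplies both $\beta$ and $\beta'$ into $\mathcal O$. It therefore lies in $(\beta\mathcal O+\beta'\mathcal O)^{-1}$, which is a union of at most $\gcd(k,k')$ cosets of $\mathcal O$. The number of possible $\vartheta$ is thus
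$$\lessapprox\gcd(k,k')\,T^{5/6}R^{-2}\,(1+T^{2/3}R^{-3}).$$

By the divisor bound, $\sum_{\beta,\beta'}\gcd(k,k')\lessapprox R^4$. So the number of tuples with $\gamma\ne0$ is
$$\lessapprox T^{5/2}R^2+T^{19/6}R^{-1}\ll T^{19/6}.$$
This proves (5.5).

**Step 5: conclusion.** Apply Hölder's inequality to (5.3), and use (5.4) and (5.5):
$$\mathcal B\lessapprox T^{-1/3}\Big(\sum\nu_R\Big)^{5/6}\Big(\sum\nu_R^2\Big)^{1/12}\Big(\sum\mathcal E_n^{12}\Big)^{1/12}\lessapprox T^{-\frac13+\frac{19}6\cdot\frac{11}{12}+\frac5{12}}=T^{3-\frac1{72}}.$$
This proves Lemma 12 and completes the proof of Theorem 5. ∎

## 6. The coefficient $c_3$

### 6.1. The double pole

If $F$ is a field, Theorem 5(a) shows that $\Psi(s,s)$ has at most a simple pole at $3/4$. So only $F=\mathbb Q^2$ contributes to $c_3$. Take this $F$, with $W=W_F$.

Fix $(j,\mathfrak m)$. The function $PZ_{j,\mathfrak m}$ is holomorphic on three tubes:

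- on $\Re u,\Re w>2/3$, by (∗);
- on $\Re w>2$, $\Re(u+w)>2$, by (E1) and the convexity bound;
- on $\Re u<-1$, $\Re(u+w)>1$, by (E3), (3.4) and the convexity bound.

These continuations agree on the overlaps, and the union of the tubes is connected. As in [DGH], we apply Bochner's theorem that a holomorphic function on a connected tube extends to its convex hull [Hö, Theorem 2.5.10]. It follows that
$$r_{j,\mathfrak m}(u)=\lim_{w\to3/2-u}(u+w-\tfrac32)^2Z_{j,\mathfrak m}(u,w)$$
is meromorphic for $\Re u<5/6$. We compute it for $\Re u<-1$ from (E3).

In (3.4), only $y=1$ gives a double pole at $w=1$, and this term occurs only when $\mathfrak n$ is a square. Write $j_p,\mathfrak n_p$ for $p$-parts. For $p\notin S$,
$$\frac14\sum_{z\in H(F_p)}\frac{\mu^2(j_pn_z)\chi_z(\mathfrak n_p)}{n_z}=\mathbf 1_{\mathfrak n_p\text{ square}}\Big(1+\mathbf 1_{p\nmid j}\,\frac{\#\{\mathfrak p\mid p:\ \mathfrak p\nmid\mathfrak n\}}p\Big).$$
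Comparing with (3.4) and summing over $\mathfrak a$ in (E3), we obtain
$$r_{j,\mathfrak m}(u)=\widehat{W\gamma_S}(1)\prod_{p\in S}\Big(1-\frac1p\Big)^2\prod_{p\notin S}\Big[\Big(1-\frac1p\Big)^2\,\frac14\sum_{z\in H(F_p)}\frac{\mu^2(j_pn_z)\chi_z(\mathfrak m_p)L_p(1-u,z)}{n_z}\Big].$$
For $p\nmid h$, the bracket equals
$$(1-p^{2u-2})^{-2}\,(1-p^{-1})^2\big(1+2p^{-1}-2p^{2u-3}\big).$$
After extracting $\zeta(2-2u)^2$, the product converges absolutely for $\Re u<1$. This evaluates $r_{j,\mathfrak m}(3/4)$ and shows that it is $O(h^\epsilon)$.

By (∗),
$$\lim_{s\to3/4}(2s-\tfrac32)^2\Psi(s,s)=\sum_{j,\mathfrak m}e(j,\mathfrak m)h^{-3/4}r_{j,\mathfrak m}(3/4).$$
This sum converges absolutely and factors over the primes. By construction, for $p\notin S$ and $z\in H(F_p)$,
$$\sum_{j_p,\mathfrak m_p}\frac{e(j_p,\mathfrak m_p)\mu^2(j_pn_z)\chi_z(\mathfrak m_p)}{j_p^{u+w}N\mathfrak m_p^u}=\frac{n_z^w\,\widehat f_p(\phi(F_p,z))}{L_p(u,z)}.$$
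At $u=w=3/4$ we also have $n_z^{w-1}L_p(1-u,z)/L_p(u,z)=\gamma_p(z_1)\gamma_p(z_2)$. Therefore
$$\lim_{s\to3/4}(2s-\tfrac32)^2\Psi(s,s)=\zeta(\tfrac12)^2\,m'_\infty\prod_p(1-p^{-1})^2(1-p^{-1/2})^2m'_p,$$
where, at every place $v$ and with $u=w=3/4$,
$$m'_v=\frac14\sum_{z_1,z_2\in H(\mathbb Q_v)}\widehat f_v\big(\mathbb Q_v[\sqrt{z_1z_2}],z_1\big)\,\gamma_v(z_1)\gamma_v(z_2).\tag{6.1}$$
Here we used $\phi(\mathbb Q_v^2,(z_1,z_2))=(\mathbb Q_v[\sqrt{z_1z_2}],z_1)$.

Since $(x,z_1)_K=(Nx,z_1)_v$, formula (2.1) turns (6.1) into $\sum_\tau f_v(\tau)\Delta_v(\tau)/|\operatorname{Aut}\tau|$. Thus restoring the factor $C_S^{-3/4}$ replaces each $m'_v$ by $m_v$.

There remain a factor $1/4$ from (2.3), a factor $1/4$ from $(2s-\frac32)^2$, and a factor $4/3$ from $X^s/s$. Their product is $1/12$, which gives the formula in Theorem 1.

### 6.2. Positivity

Every local type has $(d,d')_v=1$. We evaluate $\Delta_v$ on all such pairs directly from its definition.

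At $v=\infty$, put $G=4\Gamma(1/4)^2/\sqrt{2\pi}$. Then $\Delta_\infty=G/2$ if $d,d'>0$, and $\Delta_\infty=G/(2\sqrt2)$ otherwise.

At a prime $p$, put $t=p^{-1/4}$. In the tables below, rows give $d$, columns give $d'$, and a dash marks pairs that do not occur. For odd $p$, with $\varepsilon$ a nonsquare unit:

| | $1$ | $\varepsilon$ | ramified |
|---|---|---|---|
| $1$ | $1+4t^2+t^4$ | $(1+t^2)^2$ | $2t(1+t^2)$ |
| $\varepsilon$ | $(1+t^2)^2$ | $1+t^4$ | – |
| ramified | $2t(1+t^2)$ | – | $2t^2$ |

For $p=2$:

| | $1$ | $5$ | $-1,-5$ | $\pm2,\pm10$ |
|---|---|---|---|---|
| $1$ | $2+4t^2$ | $2+2t^2$ | $1+3t^2$ | $2t(1+t^2)$ |
| $5$ | $2+2t^2$ | $2$ | $1+t^2$ | – |
| $-1,-5$ | $1+3t^2$ | $1+t^2$ | – | $2t^3$ |
| $\pm2,\pm10$ | $2t(1+t^2)$ | – | $2t^3$ | $1$ |

All values are positive, so $m_v>0$ for every $v$.

Now let $p$ be odd and unrestricted, and give each type the mass $1/|\operatorname{Aut}\tau|$. Each of the four unramified pairs $(d,d')$ has mass $1/4$ at conductor $1$ and mass $1/4$ at conductor $p^2$. Types with reflection inertia have total mass $2$ and conductor $p$. Types with inertia of order 4 have total mass $1$ and conductor $p^2$. Hence
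$$m_p=(1+t^2)^2(1+t^6)+4t^4(1+t^2)+2t^8,$$
which is the value in Corollary 3. The Euler factor in Theorem 1 is then $1+O(p^{-3/2})$. So the product converges absolutely and $c_3>0$. This completes the proofs of Theorems 1 and 2. ∎

### 6.3. Proof of Corollary 3

The types $(\mathbb R^4,\mathbb R^2)$, $(\mathbb R^2\times\mathbb C,\mathbb R^2)$, $(\mathbb C^2,\mathbb R^2)$ and $(\mathbb C^2,\mathbb C)$ have $8,4,8,4$ automorphisms respectively. Hence $m_\infty=\lambda_rG/16$.

It remains to compute $m_2$. We use (6.1) with $f_2=C^{-3/4}$.

Let $k/\mathbb Q_2$ have ramification index $e$ and residue field of size $q$, and put $\beta=q^{-3/4}$. For $0\le i\le e$, the square classes of discriminant exponent at most $2i$ form a subgroup $U_i$ of order $2q^i$, with annihilator $U_{e-i}$. All other classes have exponent $2e+1$. So the transform of $x\mapsto N\operatorname{Disc}(k[\sqrt x]/k)^{-3/4}$ is
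$$z\longmapsto q^e\beta^{2e}\big(1+\chi_z(\mathfrak p)\beta\big)\mathbf 1_{U_0}(z)+(1-\beta^2)\sum_{0\le i<e}q^i\beta^{2i}\,\mathbf 1_{U_{e-i}}(z).$$

Let $K=\mathbb Q_2[\sqrt{z_1z_2}]$. The conductor–discriminant formula determines which $U_i$ contain $z_1$. With $t=2^{-1/4}$, the contributions to $4m_2$ are as follows.

- **$K$ split.** The transform is $(1+t^2/2\pm t/2)^2$ at $z_1=1,5$, is $(1-t^2/2)^2$ at $z_1=-1,-5$, and is $0$ otherwise. The contribution is $45/4+29t^2/2$.
- **$K$ the unramified field.** The transform is $11/8+t^2/4$ at $z_1=1,5$, is $7/8$ at $z_1=-1,-5$, and is $0$ otherwise. The contribution is $21/4+7t^2/2$.
- **$K$ ramified, of discriminant $D=4$ or $8$.** Four classes $z_1$ lie in $U_0$, two with each sign of $\chi_{z_1}(\mathfrak p)$. They give $D^{-3/4}(5/4+t^2/2\pm t^3/2)$. The other four give $D^{-3/4}(1-t^2/2)$ if $D=4$, and $D^{-3/4}(3/4+t^2/2)$ if $D=8$. The two fields with $D=4$ contribute $9/2+3t^2$ in total. The four with $D=8$ contribute $4+5t^2$.

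The sum is $25+26t^2=25+13\sqrt2$. ∎
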